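\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\Sp{\mathbb S}
\def\B{\mathbb B}\def\Ex{\mathbb E}
\def\mM{\mathcal M}\def\mN{\mathcal N}
\def\rE{{\rm E}_p}\def\Erel{\overline{\rm E}_p}
\def\var{\operatorname{var}}\def\osc{\operatorname{osc}}
\def\diam{\operatorname{diam}}\def\dist{\operatorname{dist}}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}

\begin{document}
\title{Whitehead products and the weak density of smooth maps in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bethuel's counterexample to the sequential weak density of smooth maps in
$W^{1,p}(\mM,\mN)$ rests on branched transportation at the critical exponent.
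He conjectured that obstructions persist beyond that exponent. We prove this
for all iterated Whitehead products of homotopy classes of lowest degree. As a
consequence, for a large class of targets, which contains every simply
connected closed $4$-manifold with $b_2\ge3$, weak density fails for
\emph{every} $2<p<\dim\mM$.

We also show that the conjecture is false in general. For every large integer
$p$ we construct two simply connected targets with $\pi_p=\Z$ and with the same
transportation exponent, lying beyond the critical one. On balls of any
dimension larger than $p$, weak density holds for the first target and fails
for the second.
\end{abstract}

\section{Introduction}
\subsection{Setting and statements}

Let $\mM$ be a compact Riemannian manifold, possibly with boundary, and let
$\mN$ be a closed connected submanifold of a Euclidean space. We write
$\rE(u,\Omega)=\int_\Omega|\nabla u|^p$. We say that \emph{weak density holds}
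in $W^{1,p}(\mM,\mN)$ if every map in this space is the weak limit of a
sequence of smooth maps from $\mM$ to $\mN$.

Weak density can fail only when $p<\dim\mM$. If $p$ is not an integer, it
fails as soon as $\pi_{[p]}(\mN)\ne0$ \cite{Be1}. For integer $p\ge2$, it holds
when $\mN$ is $(p-1)$-connected \cite{Ha}; further targets are treated in
\cite{PR} for $p=2$. The first counterexample on a ball with an integer
exponent is due to Bethuel \cite{Be2}, with $p=3$ and $\mN=\Sp^2$. Detaille and
Van Schaftingen \cite{DV} extended it to $p=4n-1$ and $\mN=\Sp^{2n}$. They also
found, for each $p\ge2$, a counterexample whose target depends on $p$ and has
infinite fundamental group.

Our first result settles the question at all exponents for many targets. We
denote by $b_i$ the Betti numbers of $\mN$.

\begin{theorem}\label{all}
Assume that $\mN$ is simply connected and that
\begin{equation}\label{betti}
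1-b_2t+\sum_{i\ge4}b_i\,t^{i-2}\le0\quad\text{for some }t\in(0,1).
\end{equation}
Let $1\le p<\dim\mM$ be a real number. Then weak density holds in
$W^{1,p}(\mM,\mN)$ if and only if $p\le2$.
\end{theorem}

Condition \eqref{betti} holds in dimension $4$ if $b_2\ge3$, for instance for a
K3 surface. It holds in dimension $5$ if $b_2\ge2$, and in dimension $6$ if
$b_2\ge5$. To our knowledge, no compact target was known for which weak density
on balls fails at infinitely many integer exponents. The product of such a
manifold with the target $\mathbb T^3\#\mathbb T^3$ of \cite{DV} is a target for
which it fails for all $1<p<\dim\mM$.

Theorem \ref{all} follows from a purely topological criterion.

\begin{theorem}\label{lowest}
Assume that $\mN$ is simply connected, and let $k$ be the least integer such
that $\pi_k(\mN)$ is infinite. Suppose that an iterated Whitehead product of two
or more elements of $\pi_k(\mN)$ has infinite order in $\pi_p(\mN)$. Then weak
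density fails in $W^{1,p}(\mM,\mN)$ whenever $\dim\mM>p$.
\end{theorem}

The counterexamples for spheres in \cite{Be2,DV} correspond to products of two
elements. Longer products require a different mechanism, described below.

For $\mN$ simply connected and $\alpha\in\pi_p(\mN)$, let $\nu(\alpha)$ be the
infimum of $\rE(f,\Sp^p)$ over the smooth maps $f$ in the class $\alpha$. Our
second main result shows that neither the homotopy groups up to degree $p$ nor
the growth of $\nu$ decide the problem.

\begin{theorem}\label{twins}
For every sufficiently large integer $p$, there exist $0<\beta<p/(p+1)$ and
simply connected closed manifolds $\mN^+$, $\mN^-$ with the following
properties.
\begin{itemize}
\item[(i)] $\pi_i(\mN^+)\cong\pi_i(\mN^-)$ for $i\le p$. The group
$\pi_p(\mN^\pm)$ is infinite cyclic, generated by an iterated Whitehead product
$g^\pm$, and $c|d|^\beta\le\nu(d\,g^\pm)\le C|d|^\beta$ for all $d\in\Z$.
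\item[(ii)] Weak density holds in $W^{1,p}(\B^m,\mN^+)$ for every $m$.
\item[(iii)] Weak density fails in $W^{1,p}(\B^m,\mN^-)$ for every $m>p$.
\end{itemize}
\end{theorem}

As far as we know, (ii) is the first density result for a simply connected
target in the presence of a class of infinite order in $\pi_p$ which is
invisible in homology.

\subsection{Relaxed energy and transportation of topological charges}

The relaxed energy $\Erel(u,\Omega)$ is the infimum of
$\liminf\rE(u_i,\Omega)$ over the sequences of smooth maps converging to $u$ in
measure. In dimension $p+1$ it is governed by the cost of connecting the
singularities of $u$, where a line carrying the charge $\alpha$ costs
$\nu(\alpha)$ per unit length. This picture goes back to \cite{BCL}; see Hardt
and Rivi\`ere \cite{HR} and Canevari and Orlandi \cite{CO} for general targets.

When $\nu(d\alpha)$ grows like $|d|^\beta$, this is a branched transportation
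problem. Its critical exponent, at and below which the Lebesgue measure cannot
be irrigated, is $\beta=p/(p+1)$. The Hopf invariant is exactly critical
\cite{Ri}. In the concluding remarks of the introduction of \cite{Be2}, Bethuel
proposes the exponents of \cite{HR} as the relevant parameters for general
targets, and conjectures an obstruction when they lie beyond the critical value.
We understand this as the range $\beta<p/(p+1)$.

An iterated Whitehead product $g$ of $\ell$ classes of degrees
$k_1,\dots,k_\ell\ge2$ has \emph{weight} $w=\sum k_i$ and degree $p=w-\ell+1$.
It satisfies $\nu(dg)\le C|d|^{p/w}$, so it is beyond the critical value when
$\ell\ge3$. The general form of our obstruction is the following.

\begin{theorem}\label{general}
Let $\mN$ be simply connected. Let $g=[\gamma,g']\in\pi_p(\mN)$ be an iterated
Whitehead product of weight $w$, whose outer factor $\gamma$ belongs to
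$\pi_k(\mN)$, and set $\beta=p/w$. Assume that there is a homomorphism
$H:\pi_p(\mN)\to\R$ such that $H(g)\ne0$ and
\begin{equation}\label{sharp}
|H(\alpha)|^\beta\le C\,(1+\nu(\alpha))\quad\text{for all }\alpha\in\pi_p(\mN).
\end{equation}
If $\beta>1-1/k$, then weak density fails in $W^{1,p}(\mM,\mN)$ whenever
$\dim\mM>p$.
\end{theorem}

The condition $\beta>1-1/k$ holds whenever $k$ is the smallest of the $k_i$,
since then $\beta=1-(\ell-1)/w$ and $w\ge k\ell$. It cannot be dropped, because
$\mN^+$ satisfies all the other assumptions.

\subsection{How to produce counterexamples}

The maps in \cite{Be2,DV} have equal charges placed on a regular grid. For
$\beta<p/(p+1)$, the cost of connecting such a grid is dominated by the smallest
scale and is bounded by the energy, so no obstruction results.

We use instead a periodic map representing $\gamma$ as a background. Charges
can be created in this background along $k$-planes, by changing the map only in
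thin neighborhoods of these planes. If $\beta>1-1/k$, carrying the charges away
costs much more than the volume of the neighborhoods. We place such planes at
many scales, along the holes of a Sierpi\'nski carpet, so that all the scales
share the energy of one background.

\begin{proposition}\label{carpet}
Under the assumptions of Theorem \ref{general}, for every large odd integer $K$
there are $L\ge1$ and a map $u_K\in W^{1,p}_{\rm loc}(\R^{p+1},\mN)$, periodic
with period $L$ in each variable, such that
\[
\rE\big(u_K,(0,L)^{p+1}\big)\le CL^{p+1},\qquad
\Erel\big(u_K,(0,L)^{p+1}\big)\ge c\,K^{k\beta-k+1}L^{p+1}.
\]
The constants $c,C>0$ do not depend on $K$.
\end{proposition}

\subsection{On the proof of weak density for $\mN^+$}

Let $m>p$, and let $\mathcal R$ be the set of maps in $W^{1,p}((0,1)^m,\mN^+)$
which are smooth outside a closed $\mathcal H^{m-p}$-null set. This set is
strongly dense \cite{Be1}. Let $u\in\mathcal R$. If the boundary of an affine
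simplex $\sigma=(a_0,\dots,a_{p+1})$ avoids the singularities of $u$, we denote
by ${\rm ch}(\sigma)\in\Z\cong\pi_p(\mN^+)$ the class of $u$ on $\partial\sigma$.
This is a cocycle. The next result corrects it by a coboundary, so that its cost
becomes summable over all scales.

\begin{proposition}\label{cocycle}
Let $p$ be large and $u\in\mathcal R$. There are a closed
$\mathcal H^{m-p}$-null set $\Sigma$, outside which $u$ is smooth, and an
integer-valued alternating measurable function $\hat h$ on the affine
$p$-simplices avoiding $\Sigma$, with the following properties. The function
$\hat h$ vanishes on all sufficiently small simplices near any given compact
subset of $(0,1)^m\setminus\Sigma$, and $\hat\kappa=\delta\hat h-{\rm ch}$
satisfies
\begin{equation}\label{mainest}
\int\frac{|\hat\kappa(\sigma)|^\beta}{(\diam\sigma)^{p+m(p+1)}}
\,da_0\cdots da_{p+1}\le C\,\rE(u),
\end{equation}
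where $C$ does not depend on $u$.
\end{proposition}

Up to rounding, $\hat\kappa$ is an iterated integral with two features. First,
all but four of its inner factors involve only the oscillation of a $2$-form, so
that Littlewood--Paley theory applies. Second, it depends only on faces of
dimension about $3p/5$. On these faces, the X-ray transform gains enough
integrability to compensate for the concave power $\beta$.

\subsection{Concluding remarks and open questions}

We do not obtain a characterization of all targets. Theorem \ref{twins} shows
that such a characterization has to involve more than the function $\nu$. Our
results suggest comparing $\beta$ with $1-1/k$, where $k$ is the least dimension
of a plane along which charges can be created. We do not know whether this
threshold is sharp, nor the least $p$ for which Theorem \ref{twins} holds. It
would also be interesting to know whether weak density fails at infinitely many
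integer exponents for every rationally hyperbolic target.

Section 2 collects the topological tools. Proposition \ref{carpet} is proved in
Section 3. Section 4 constructs $\mN^\pm$ and the cocycle, and Section 5 proves
Proposition \ref{cocycle}, using an estimate from the Appendix. The theorems
are deduced in Section 6.

\section{Some topological background}

The energy $\rE$ is conformally invariant in dimension $p$, and points have zero
$p$-capacity there. Hence $\nu$ may be computed with maps $\R^p\to\mN$ equal to
a prescribed constant outside an arbitrarily small ball. In particular $\nu$ is
subadditive. We refer to \cite{Wh,FHT} for the classical facts used below.

\subsection{Whitehead products}

Let $f$, $f'$ be maps defined on cubes $S$, $S'$ of dimension at least $2$, and
equal to the base point on their boundaries. Their Whitehead product is the
class of the map on $\partial(S\times S')$ which equals $f(s)$ on
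$S\times\partial S'$ and $f'(t)$ on $\partial S\times S'$. It is bilinear. The
next observation is due to Gromov \cite{Gr}.

\begin{lemma}\label{gromov}
Let $g\in\pi_p(\mN)$ be an iterated Whitehead product of weight $w$, possibly
with a single factor. For every integer $\rho\ge1$, the class $\rho^wg$ has a
$C$-Lipschitz representative on $[0,\rho]^p$, equal to the base point on the
boundary. Moreover $\nu(dg)\le C|d|^{p/w}$.
\end{lemma}

\begin{proof}
For a single factor, repeat a representative periodically. For a bracket, use
induction and bilinearity, and compose with the dilate by $\rho$ of a fixed
Lipschitz map of degree one from $[0,1]^p/\partial[0,1]^p$ to
$\partial[0,1]^{p+1}$. For the last assertion, write $|d|$ in base $2^w$ and use
subadditivity.
\end{proof}

\subsection{Iterated integrals}

Let $\Gamma:U\times[0,1]\to\mathcal X$ be a smooth family of piecewise smooth
paths in a manifold $\mathcal X$. Given forms $\omega_i$ of degrees $k_i\ge2$,
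let $\dot\omega_i(s)$ be the form on $U$ obtained by contracting
$\Gamma^*\omega_i$ with $\partial_s$. Chen's iterated integral is the form
\[
\int\omega_1\cdots\omega_j=\int_{0<s_1<\dots<s_j<1}
\dot\omega_1(s_1)\wedge\dots\wedge\dot\omega_j(s_j)\,ds,
\]
of degree $\sum(k_i-1)$ and length $j$. We use three facts from \cite{Ch}.
\begin{itemize}
\item[(C1)] If $d\omega_i=0$ and $\omega_i\wedge\omega_{i+1}=0$ for all $i$, then
\[
d\int\omega_1\cdots\omega_j=\pm\,\Gamma_0^*\omega_1\wedge\int\omega_2\cdots\omega_j
\pm\Big(\int\omega_1\cdots\omega_{j-1}\Big)\wedge\Gamma_1^*\omega_j,
\]
where $\Gamma_0,\Gamma_1$ are the endpoint maps.
\item[(C2)] On a concatenation of two paths, $\int\omega_1\cdots\omega_j$ is the
sum over $i$ of the products of $\int\omega_1\cdots\omega_i$ on the first path
and $\int\omega_{i+1}\cdots\omega_j$ on the second.
\item[(C3)] If $\mN$ is simply connected, every class in $H^*(\Omega\mN;\R)$ is
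represented by a linear combination of iterated integrals of forms coming from
the minimal model of $\mN$.
\end{itemize}

Let ${\rm X}\phi(l)=\int_l\phi$ be the X-ray transform in $\R^n$, where the
space of lines carries its invariant measure $dl$. Drury \cite{Dr} proved that
\begin{equation}\label{drury}
\|{\rm X}\phi\|_{L^\fa}\le C\|\phi\|_{L^\fb}\quad\text{if }1\le\fa<n+1
\text{ and }\frac n\fb=1+\frac{n-1}\fa .
\end{equation}

Let $f:\R^p\to\mathcal X$ be smooth and constant outside a compact set. The
lines parallel to a unit vector $e$ give a family of loops parametrized by
$e^\perp$. If $\sum(k_i-1)=p-1$, let $I_e(f)$ be the integral of
$\int\omega_1\cdots\omega_j$ over this family. The following estimate is a
variant of those in \cite{HR}. For Lipschitz bounds obtained from iterated
integrals, see \cite{El}.

\begin{lemma}\label{period}
We have $\fint_{\Sp^{p-1}}|I_e(f)|\,de\le C\,\rE(f)^{(p-1+j)/p}$, where $C$
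depends only on $p$ and on bounds for the $\omega_i$ on the image of $f$.
\end{lemma}

\begin{proof}
The left-hand side is at most $C\int\prod_i{\rm X}(|\nabla f|^{k_i})\,dl$. Apply
H\"older's inequality with the exponents $\fa_i=(p-1)/(k_i-1)$, and then
\eqref{drury} with $n=p$ and $\fb_i=p/k_i$. Finally $\sum k_i=p-1+j$.
\end{proof}

\begin{lemma}\label{automatic}
Let $\mN$ and $k$ be as in Theorem \ref{lowest}, and let $p=\ell(k-1)+1$. Then
every homomorphism $H:\pi_p(\mN)\to\R$ satisfies \eqref{sharp} with
$\beta=p/(k\ell)$.
\end{lemma}

\begin{proof}
By the Cartan--Serre theorem, $\pi_p(\mN)\otimes\R$ injects into
$H_{p-1}(\Omega\mN;\R)$. By (C3), there is therefore a fixed linear combination
of integrals $I_e(f)$ which equals $H([f])$ for all $f$ and $e$. The minimal
model vanishes in degrees $1,\dots,k-1$, so all $k_i\ge k$ and all lengths are at
most $\ell$. Since $p-1+\ell=k\ell$, Lemma \ref{period} concludes the proof.
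\end{proof}

\subsection{Whitehead products of infinite order}

\begin{lemma}\label{golod}
If $\mN$ is simply connected and satisfies \eqref{betti}, then for every
$\ell\ge1$ some iterated Whitehead product of $\ell$ elements of $\pi_2(\mN)$
has infinite order in $\pi_{\ell+1}(\mN)$.
\end{lemma}

\begin{proof}
Let $(\mathbb L(V),\partial)$ be the minimal Quillen model of $\mN$. It is a
free graded Lie algebra with $\dim V_{i-1}=b_i$ for $i\ge2$. Its homology is
$\pi_{*+1}(\mN)\otimes\Q$, with the Whitehead bracket up to sign. Let
$\mathfrak L$ be the quotient of $\mathbb L(V)$ by the ideal generated by
$V_{\ge2}$ and $\partial V$. The quotient map kills all boundaries. So it
suffices to show that $\mathfrak L$ is nonzero in every positive degree. As
$\mathfrak L$ is generated in degree one, this means that
$\dim\mathfrak L=\infty$.

The enveloping algebra of $\mathfrak L$ has $b_2$ generators of degree one, and
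at most $b_i$ relations of degree $i-2$ for each $i\ge4$. By the
Golod--Shafarevich inequality \cite{GS}, its Hilbert series $P$ satisfies
$P(t)\,(1-b_2t+\sum_{i\ge4}b_it^{i-2})\ge1$ coefficientwise. If $\mathfrak L$
were finite dimensional, $P$ would converge on $(0,1)$ by the
Poincar\'e--Birkhoff--Witt theorem. This contradicts \eqref{betti}.
\end{proof}

\section{Proof of Proposition \ref{carpet}}

Let $q=p+1-k$ be the degree of $g'$. We write points of $\R^{p+1}$ as
$(s,t)\in\R^k\times\R^q$. Constants in this section do not depend on $K$.

\subsection{Construction of $u_K$}

Set $J=K^q$ and $L=K^J$. We start from the cube $[0,L]^q$, which we call
retained. For $j=J,\dots,1$, we cut each retained cube of side $K^j$ into $K^q$
cubes of side $\rho_j=K^{j-1}$. The central one is a \emph{hole of generation
$j$}, and the others are retained. For each $j$, the retained cubes of side
$K^j$ fill a fraction at least $(1-K^{-q})^J\ge1/4$ of $[0,L]^q$. We repeat this
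pattern periodically.

Let $f:\R^k\to\mN$ be the periodic extension of a Lipschitz representative of
$\gamma$ on the unit cube. We set $u_K(s,t)=f(s)$ if $t$ lies in no hole.

Let $D$ be a hole of side $\rho$. Lemma \ref{gromov} provides a $C$-Lipschitz
representative $f_D$ of $\rho^{w-k}g'$ on $D$. For each cube $S$ of the grid
$\rho\Z^k$, we set
\[
u_K(s,t)=f(s)\ \text{ on }S\times\partial D,\qquad
u_K(s,t)=f_D(t)\ \text{ on }\partial S\times D.
\]
We extend $u_K$ to $S\times D$ homogeneously of degree zero about the center.
Periodic singularities built from a Whitehead product already appear in
\cite{DV}.

These definitions agree on the interfaces, and the energy in $S\times D$ is at
most $C\rho^{p+1}$. This gives the upper bound in Proposition \ref{carpet}.

The center of $S\times D$ is a singularity of charge $\pm\rho^wg$, with the same
sign for all $S$ and $D$. We normalize $H$ so that its value on this charge is
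$\rho^w$. Since $K$ is odd, the coordinates of the singularities lie in
$\frac12+\Z$.

\subsection{From smooth approximations to flows}

Let $u_i$ be smooth maps converging almost everywhere to $u_K$ on $(0,L)^{p+1}$,
with energies at most $E$. For $a\in(0,1/4)^{p+1}$, consider the cells of the
grid $a+\Z^{p+1}$ contained in $(0,L)^{p+1}$. By the theorems of Fubini and
Fatou, we may choose $a$ and a subsequence with two properties. The energies of
$u_i$ and $u_K$ on the skeleta of dimensions $p$ and $p-1$ are at most
$C(E+L^{p+1})$, and $u_i\to u_K$ almost everywhere on the $(p-1)$-skeleton. By
Morrey's embedding, this convergence is uniform.

Fix $i$ large. For an oriented $p$-face $F$, define a map on
$\partial(F\times[0,1])$ by $u_i$ on the bottom, by $u_K$ on the top, and on the
sides by the projection onto $\mN$ of their linear interpolation. Let $\phi(F)$
be the value of $H$ on its class. By \eqref{sharp},
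\begin{equation}\label{flowup}
\sum_F|\phi(F)|^\beta\le C(E+L^{p+1}).
\end{equation}

The map $u_i$ is null-homotopic on the boundary of every cell. Hence, with
suitable orientations, the flux of $\phi$ out of a cell is the sum of the
numbers $\rho^w$ over the singularities it contains. So $\phi$ is a flow on the
dual graph, with nonnegative sources, whose only sink is the exterior.

\subsection{A lower bound for the cost of the flow}

By the flow decomposition theorem, the mass of the sources can be sent to the
exterior along weighted paths, in such a way that the total weight through each
face $F$ is at most $|\phi(F)|$.

Fix $j$. At least a quarter of the cubes of the grid $K^j\Z^{p+1}$ in
$[0,L]^{p+1}$ contain singularities of generation $j$. In each such cube their
total mass is
\[
Q_j=K^k\rho_j^w .
\]
Keep only those at distance at least $K^j/4$ from the boundary of their cube.
They carry a fraction at least $3^{-k}$ of the mass. Keep only the first
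$\lfloor K^j/8\rfloor$ steps of the paths which start from them. For $K$ large,
these truncated paths stay in their cube. Their total weight $\phi_j(F)$ through
$F$ therefore satisfies
\[
\phi_j(F)\le\min(|\phi(F)|,Q_j),\qquad
\sum_F\phi_j(F)\ge c\,K^j\,(L/K^j)^{p+1}\,Q_j .
\]

Since $0<\beta<1$ and $Q_{j+1}\ge2Q_j$, summing two geometric series gives
$\sum_jQ_j^{\beta-1}\min(\lambda,Q_j)\le C\lambda^\beta$ for all $\lambda\ge0$.
Moreover $Q_j^\beta=K^{k\beta}K^{(j-1)p}$. Consequently
\[
C\sum_F|\phi(F)|^\beta\ge\sum_{j=1}^JQ_j^{\beta-1}\sum_F\phi_j(F)
\ge c\,J\,K^{k\beta-p}L^{p+1}=c\,K^{k\beta-k+1}L^{p+1}.
\]
The exponent $k\beta-k+1$ is positive. For $K$ large, comparison with
\eqref{flowup} gives the required lower bound for $E$. \qed

\section{The manifolds $\mN^\pm$ and the cocycle}

\subsection{Construction of $\mN^\pm$}

In Sections 4 and 5, $p$ is large and
\[
k=\lfloor2p/5\rfloor,\quad r=p+1-2k,\quad n=k+r,\quad w=2k+2r,\quad\beta=p/w .
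\]
Let $W=\Sp^2\vee\Sp^k\vee\Sp^k$, and let $\xi,\eta,\eta'$ be the classes of the
three spheres. With $r$ factors $\xi$, we set
\[
g^+=[\eta,[\xi,[\xi,\dots,[\xi,\eta']\dots]]],\qquad
g^-=[\xi,[\xi,\dots,[\xi,[\eta,\eta']]\dots]] .
\]
Both belong to $\pi_p(W)$ and have weight $w$.

By the Bott--Samelson theorem, $H_*(\Omega W;\Z)$ is the tensor algebra on
$\xi,\eta,\eta'$. The Hurewicz map $\pi_p(W)\to H_{p-1}(\Omega W;\Z)$ sends
Whitehead products to graded commutators, up to sign. Let
$H^+,H^-:\pi_p(W)\to\Z$ be the coefficients of the words $\eta\,\xi^r\eta'$ and
$\xi^r\eta\,\eta'$ respectively, with signs chosen so that $H^\pm(g^\pm)=1$.

Embed $W$ as a polyhedron in a Euclidean space, and let $O$ be an open
neighborhood which deformation retracts onto it. Pull back normalized bump
volume forms by smooth maps from $O$ to the three spheres. This gives closed
forms $x,y,y'$ on $O$, of degrees $2,k,k$, dual to $\xi,\eta,\eta'$, with
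\emph{disjoint supports} and $x\wedge x=0$. We take the base point outside the
supports. By (C1), the forms
\begin{equation}\label{words}
\int y\,x^r\,y'\qquad\text{and}\qquad\int x^r\,y\,y'
\end{equation}
are closed on the loop space, where $x^r$ stands for $r$ consecutive letters
$x$. By (C2), they represent $H^+$ and $H^-$ up to sign.

The group $\pi_p(W)$ is finitely generated. Attach $(p+1)$-cells to $W$ along
generators of $\ker H^\pm$, and call the result $Y^\pm$. Then $H^\pm$ identifies
$\pi_p(Y^\pm)$ with $\Z$, and $\pi_i(Y^\pm)=\pi_i(W)$ for $i<p$. We define
$\mN^\pm$ as the boundary of a smooth regular neighborhood of a polyhedral model
of $Y^\pm$ in $\R^{2p+5}$. By general position, the retraction $\mN^\pm\to Y^\pm$
is an isomorphism on $\pi_i$ for $i\le p$. We keep the notation $g^\pm$, $H^\pm$
on $\mN^\pm$.

The next lemma uses the projection method of \cite{HL}.

\begin{lemma}\label{project}
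Let $u:\Omega\to\mN^\pm$ be smooth on an open set $\Omega\subset\R^m$, where
$m\ge p$. There are a relatively closed $\mathcal H^{m-p}$-null set
$\Sigma\subset\Omega$ and a smooth map $v$, from $\Omega\setminus\Sigma$ to a
fixed compact subset of $O$, such that $\rE(v)\le C\,\rE(u)$ and
\[
H^\pm([v\circ f])=H^\pm([u\circ f])\quad\text{for every }
f:\Sp^p\to\Omega\setminus\Sigma .
\]
The map $v$ is a function of $u$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be a neighborhood of $\mN^\pm$ made of cubes of a fine grid and
contained in a tubular neighborhood. Let $\mathcal Z$ be its dual skeleton of
codimension $p+1$. Successive radial projections retract
$\mathcal U\setminus\mathcal Z$ onto the $p$-skeleton. On that skeleton, the map
$\mathcal U\to\mN^\pm\to Y^\pm$ is homotopic to a Lipschitz map into $W$.

Compose these two maps, and mollify at a scale which is a small multiple of
$\dist(\cdot,\mathcal Z)$. We obtain a map $\mathcal P$ into a compact subset of
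$O$, smooth outside $\mathcal Z$, with
$|\nabla\mathcal P|\le C/\dist(\cdot,\mathcal Z)\in L^p$. For almost every small
vector $a$, the map $u+a$ is transverse to the planes containing $\mathcal Z$. By
Fubini's theorem, $v=\mathcal P(u+a)$ satisfies the energy bound for one such
$a$.
\end{proof}

When $m=p$, the set $\Sigma$ is empty. The integrals \eqref{words} have length
$r+2=w-p+1$. So Lemmas \ref{gromov}, \ref{period} and \ref{project} give
\begin{equation}\label{growth}
c|d|^\beta\le\nu(d\,g^\pm)\le C|d|^\beta .
\end{equation}

\subsection{A cocycle determined by faces of dimension $n$}

From now on $H=H^+$. Let $f:\Delta^d\to O$ be smooth, where $\Delta^d$ is the
standard simplex. To $(X,Z,X')\in(\Delta^d)^3$ we associate the image under $f$
of the broken line $[X,Z]\cup[Z,X']$. We define on $(\Delta^d)^3$ the
$(p+1)$-form
\[
\Omega_f=f^*y(X)\wedge\Big(\int x^r\Big)\wedge f^*y'(X').
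\]
It is closed by (C1), because the supports are disjoint. It vanishes at all
points where $X=X'$.

Consider the Alexander--Whitney chain in $(\Delta^d)^3$,
\[
{\rm AW}_d=\sum_{0\le i\le j\le d}[0,\dots,i]\times[i,\dots,j]\times[j,\dots,d].
\]
Both ${\rm AW}_d$ and the diagonal ${\rm Diag}_d$ commute with the boundary.
Since $(\Delta^d)^3$ is convex, we may choose inductively polyhedral
$(d+1)$-chains $T_d$ such that
\[
\partial T_d={\rm AW}_d-{\rm Diag}_d-\sum_i(-1)^i(\partial_i)_*T_{d-1},
\]
where the $\partial_i$ are the face inclusions. We set
\[
\kappa(f)=\int_{{\rm AW}_{p+1}}\Omega_f\quad(d=p+1),\qquad
h(f)=\int_{T_p}\Omega_f\quad(d=p).
\]
Stokes' formula on $T_{p+1}$ gives $\kappa(f)=h(\partial f)$ for every smooth
$f:\Delta^{p+1}\to O$.

A cell of ${\rm AW}_{p+1}$ contributes to $\kappa$ only if its first and last
factors have dimension at least $k$, that is, if
\begin{equation}\label{cells}
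k\le i\le j\le n .
\end{equation}
Hence $\kappa(f)$ involves only the restriction of $f$ to the $n$-skeleton, and
it makes sense for maps defined only there. Likewise, Stokes' formula on the
cells of ${\rm AW}_{p+2}$ whose outer factors have dimension at least $k$ shows
that $\kappa(\partial f)=0$ as soon as $f$ is defined on the $(n+1)$-skeleton of
$\Delta^{p+2}$. Here and below, maps are smooth on each closed face.

\begin{lemma}\label{formula}
After possibly changing the sign in the definition of $\Omega_f$, we have
$H([f])=h(\partial f)-\kappa(f)$ for every $f:\partial\Delta^{p+1}\to O$.
\end{lemma}

\begin{proof}
\emph{Step 1: the right-hand side is a homotopy invariant.} Let $F$ be a
homotopy from $f_0$ to $f_1$. Triangulate $\Delta^{p+1}\times[0,1]$ in the
standard way. Since $n+1\le p$, the $(n+1)$-skeleton lies in
$\partial\Delta^{p+1}\times[0,1]$. So $\kappa$ is defined, and is a cocycle, on
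the whole prism. If $\Gamma$ is the image under $F$ of the lateral chain, we get
\[
\kappa(f_1)-\kappa(f_0)=\kappa(\Gamma)=h(\partial\Gamma)
=h(\partial f_1)-h(\partial f_0).
\]

\emph{Step 2: computation on a representative.} We may now assume that $f$
equals the base point outside a compact subset of the interior of the zeroth
face $\Delta=\Delta^p$. Then $\kappa(f)=0$ and
$h(\partial f)=\int_{T_p}\Omega_f$. The form $\Omega_f$ vanishes on the subset
\[
\mathcal A=\{X\in\partial\Delta\}\cup\{X'\in\partial\Delta\}\simeq\Sp^{2p-1}
\]
of $\Delta\times\Delta\times\Delta$. Modulo chains in $\mathcal A$, we have
$\partial T_p=-{\rm Diag}_p$. Fix a unit vector $e$. The polytope
\[
T'=\{(X,X',X'):\ X,X'\in\Delta,\ X'-X\in\R_+e\},
\]
suitably oriented, has the same boundary modulo $\mathcal A$. Since
$H_p(\mathcal A)=0$ and $\Omega_f$ is exact,
$\int_{T_p}\Omega_f=\int_{T'}\Omega_f$.

On $T'$ write $X=z+s_0e$ and $X'=z+s_{r+1}e$, with $z\perp e$. The form
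$\int x^r$ contains neither $ds_0$ nor $ds_{r+1}$, because these variations are
tangent to the path. So these differentials come from $y$ and $y'$. Thus
$\pm\int_{T'}\Omega_f$ is the integral $I_e(f)$ associated with
$\int y\,x^ry'$, and this equals $\pm H([f])$. The signs do not depend on $f$.
\end{proof}

\section{Proof of Proposition \ref{cocycle}}

We apply Lemma \ref{project} to $u$ on the open set where it is smooth, and we
add the singular set of $u$ to $\Sigma$. Almost every affine $p$-simplex avoids
$\Sigma$. For affine simplices we write $h(\tau)=h(v\circ\tau)$ and
$\kappa(\sigma)=\kappa(v\circ\sigma)$. By Lemma \ref{formula},
$\kappa=\delta h-{\rm ch}$.

In this section $x,y,y'$ denote the pull-backs by $v$. We set these forms and
$\nabla v$ equal to zero on $\Sigma$ and outside $(0,1)^m$. Let $\mathcal S_t$
be the set of $(p+1)$-simplices in $(0,1)^m$ of diameter at most $t$, and put
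\[
\mathcal I(\phi)=\int_0^\infty t^{-p-m(p+1)}\int_{\mathcal S_t}\phi(\sigma)
\,d\sigma\,\frac{dt}t .
\]
The left-hand side of \eqref{mainest} is a constant multiple of
$\mathcal I(|\hat\kappa|^\beta)$.

\subsection{Rounding to integers}

Let $\bar h$, $\bar\kappa$ be the alternating averages of $h$, $\kappa$ over the
orderings of the vertices. Then $\bar\kappa=\delta\bar h-{\rm ch}$. We define
$\hat h$ by rounding $\bar h$ towards zero.

There is $\varepsilon_0>0$, independent of $u$, such that any set of values of
$v$ of diameter less than $\varepsilon_0$ lies in a ball $B_0\subset O$ on which
$y$ or $y'$ vanishes. The cochains $h$ and $\kappa$ vanish on maps into $B_0$.
This gives the vanishing property of $\hat h$.

If only $v(\partial\tau)$ lies in $B_0$, cap off $v\circ\tau$ inside $B_0$. By
Lemma \ref{formula}, $h(\tau)$ is the value of $H$ on the resulting sphere. Hence
$\bar h(\tau)=h(\tau)\in\Z$.

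Call $\sigma$ \emph{bad} if $v$ oscillates by at least $\varepsilon_0$ on its
$(p-1)$-skeleton. If $\sigma$ is not bad, the previous remark shows that
$\hat\kappa(\sigma)=\bar\kappa(\sigma)$. Therefore
\[
|\hat\kappa|\le|\bar\kappa|+(p+2)\mathbf 1_{\rm bad}.
\]

The last term is handled as in \cite{Ng}. For $\sigma\in\mathcal S_t$, Morrey's
inequality on $\Delta^{p-1}$ gives, with $c$ small,
\[
\mathbf 1_{\rm bad}(\sigma)\le Ct^{p-\frac12}\sum_\tau\fint_\tau
|\nabla v|^{p-\frac12}\,\mathbf 1_{\{t|\nabla v|>c\}} .
\]
The sum runs over the $(p-1)$-faces, and the means are taken in barycentric
coordinates. Integrating first over the translations of $\sigma$, we obtain
\[
\mathcal I(\mathbf 1_{\rm bad})\le C\int_0^\infty t^{-\frac12}
\int_{\{t|\nabla v|>c\}}|\nabla v|^{p-\frac12}\,\frac{dt}t\le C\,\rE(v).
\]
It remains to prove that $\mathcal I(|\kappa|^\beta)\le C\,\rE(v)$.

\subsection{A pointwise bound}

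For a vector-valued function $\phi$ on a segment $I$, we set
\begin{equation}\label{defvar}
\var(\phi;I)=\sup\Big(\sum_i\Big|\int_{I_i}\phi\Big|^{3/2}\Big)^{2/3}
\le\int_I|\phi|,
\end{equation}
where the supremum runs over the partitions of $I$ into segments $I_i$. This is
the $\frac32$-variation of a primitive of $\phi$. If $\phi_I$ is the mean of
$\phi$ on $I$, then $\var(\phi-\phi_I;I)\le2\var(\phi-\phi_0;I)$ for every
constant $\phi_0$.

Write $[\,\cdot\,]$ for the $\frac32$-variation. Young's inequality \cite{Yo}
states that
\[
\Big[\int_0^{\,\cdot}F\,dF'\Big]\le C\,(|F(0)|+[F])\,[F'] .
\]
So an iterated integral is bounded by a constant times the product of the
variations of the primitives of its factors.

Let $\sigma\in\mathcal S_t$, and let $(X,Z,X')$ lie in the image of one of the
cells \eqref{cells}. Put $I_1=[X,Z]$, $I_2=[Z,X']$ and
\[
A=\fint_{I_1}|x|+\fint_{I_2}|x|,\qquad
V_\iota=t^{-1}\var(x-x_{I_\iota};I_\iota)\le2A\quad(\iota=1,2).
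\]
On the first segment, parametrized by $s\in[0,1]$, we have
\[
\dot x(s)=x\big((1-s)X+sZ\big)\big(Z-X,\ (1-s)\,dX+s\,dZ\big).
\]
In barycentric coordinates, $dX$ and $dZ$ have size at most $Ct$. Split
$x=x_{I_1}+(x-x_{I_1})$. The first part of $\dot x(s)$ stays in the span of two
$1$-forms which do not depend on $s$, and has size at most $Ct^2A$. The primitive
of the second part has variation at most $Ct^2V_1$, by Young's inequality. The
same holds on $I_2$.

Now expand $\int x^r$, using (C2). Every term containing more than four factors
of the first kind vanishes, since these are $1$-forms in a space of dimension at
most four. We conclude that
\begin{equation}\label{pointwise}
|\kappa(\sigma)|\le Ct^w\sum_{k\le i\le j\le n}
\fint|y(X)|\,|y'(X')|\,A^4\,\big(V_1^{r-4}+V_2^{r-4}\big),
\end{equation}
where the mean is over the barycentric coordinates of the cell $(i,j)$.
Reversing the order of the vertices exchanges the roles of $V_1$ and $V_2$, and
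those of $y$ and $y'$. So it suffices to treat one cell, and the term with
$V_1$.

\subsection{Reduction to $n$-planes}

The segment $I_1$ lies in the $n$-plane $\Pi$ spanned by $a_0,\dots,a_n$. Let
$d\Pi$ be the invariant measure on affine $n$-planes, so that
$\int\!\int_\Pi\phi\,d\Pi=C\int_{\R^m}\phi$. The Blaschke--Petkantschin formula
\cite{SW} reads
\[
da_0\cdots da_n=C\,{\rm vol}_n(a_0,\dots,a_n)^{m-n}\,
d_\Pi a_0\cdots d_\Pi a_n\,d\Pi .
\]

Given $\Pi$, $z\in\Pi$ and $t>0$, let $B=B(z,2t)\subset\R^m$. Choose
$a_0,\dots,a_n$ uniformly in $\Pi\cap B$, the other $k$ vertices uniformly in
$B$, and the barycentric coordinates of $X,Z,X'$ uniformly in their faces, all
independently. We set
\[
\Theta(z,t)=\Ex\big[\,|y(X)|\,|y'(X')|\,A^4\,V_1^{r-4}\big].
\]
In the integral over $\mathcal S_t$, we insert an average over
$z\in\Pi\cap B(a_0,t)$ and apply Jensen's inequality to the power $\beta$. The
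powers of $t$ cancel, because $w\beta=p$ and $n(m-n)+n^2+mk=m(p+1)$. So the
contribution of our term to $\mathcal I(|\kappa|^\beta)$ is at most
\[
C\int\!\!\int_\Pi\int_0^\infty\Theta(z,t)^\beta\,\frac{dt}t\,dz\,d\Pi .
\]

Let $M$ and $M_\Pi$ be the maximal operators of $\R^m$ and $\Pi$. We set
\[
G=\big(M|\nabla v|^{p-1}\big)^{\frac1{p-1}},\qquad
\Lambda=\big(M_\Pi G^{p-1}\big)^{\frac1{p-1}} .
\]
Then $|\nabla v|\le G$ everywhere, $\int_\Pi\Lambda^p\le C\int_\Pi G^p$, and
$\int_{\R^m}G^p\le C\,\rE(v)$. Proposition \ref{cocycle} is thus reduced to the
following lemma.

\begin{lemma}\label{plane}
If $p$ is large, then for every $n$-plane $\Pi$,
\[
\int_\Pi\int_0^\infty\Theta(z,t)^\beta\,\frac{dt}t\,dz\le C\int_\Pi G^p .
\]
\end{lemma}

\subsection{Proof of Lemma \ref{plane}}

Let $\theta=10/9$ and $\fa=\theta(r-4)$. By H\"older's inequality,
\begin{equation}\label{holder}
\Theta\le\big(\Ex A^{40}\big)^{1/10}\,
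\big(\Ex\,|y(X)|^\theta\,V_1^\fa\,|y'(X')|^\theta\big)^{1/\theta}.
\end{equation}

We shall use the following remark. Let $P=\sum\mu_ia_i$ be a convex combination
with fixed coefficients. Set $s=\sum_{i>n}\mu_i$ and
$z'=\sum_{i\le n}\mu_ia_i+sz\in\Pi$. If $s>0$, then conditionally on
$a_0,\dots,a_n$, the point $P$ lies in $B(z',2st)\subset B$ and has density at
most $C(st)^{-m}$.

\medskip\noindent
\emph{Step 1: $\Ex A^{40}\le C\Lambda(z)^{80}$ for almost every $z$.} By Jensen's
inequality, it suffices to bound $\Ex|\nabla v(P)|^{80}$ uniformly in $\mu$. If
$s\ge1/2$, the remark gives the bound $CG(z)^{80}$. If $s<1/2$, we get the bound
$C\,\Ex\,G(z')^{80}$, and $z'$ has density at most $Ct^{-n}$ on $\Pi\cap B$. As
$p-1\ge80$, both bounds are at most $C\Lambda(z)^{80}$.

\medskip\noindent
\emph{Step 2: the factor $y'$.} We condition on $a_0,\dots,a_n,X,Z$, which
determine $y(X)$ and $V_1$. The point $X'$ ranges over $[a_j,\dots,a_{p+1}]$ with
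$j\le n$. So its weight $s$ on the last $k$ vertices has density at most
$Cs^{k-1}$. Moreover
\[
\fint_{B(z',2st)}|\nabla v|^{k\theta}\le C\inf_{\Pi\cap B(z',2st)}G^{k\theta}
\le C\,s^{-\frac{nk\theta}{p-1}}\,\Lambda(z)^{k\theta}.
\]
Since $n\theta<p-1$ for large $p$, this is integrable in $s$. The conditional
expectation of $|y'(X')|^\theta$ is therefore at most $C\Lambda(z)^{k\theta}$.

\medskip\noindent
\emph{Step 3: passing to lines.} Let $\lambda\ne\mu\in\R^{n+1}$ be the
barycentric coordinates of $X$ and $Z$, and let
$\lambda'=(\mu-\lambda)/|\mu-\lambda|$. The entries of $\lambda$ are nonnegative
with sum $1$, and those of the unit vector $\lambda'$ have sum $0$. So these two
vectors are linearly independent, uniformly in $\lambda$ and $\mu$. Hence the
pair $(X,\sum\lambda'_ia_i)$ has density at most $Ct^{-2n}$, and its second
component has length at most $Ct$. It follows that $X$ and the direction of
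$I_1$ have a joint density at most $Ct^{-n}$ on $(\Pi\cap B)\times\Sp^{n-1}$. For
every constant $x_0$, we deduce
\[
\Ex\,|y(X)|^\theta V_1^\fa\le Ct^{1-n}\int_{l\subset\Pi}
\Big(\frac1t\int_{l\cap B}|y|^\theta\Big)
\Big(\frac1t\var(x-x_0;l\cap B)\Big)^{\fa}dl .
\]

We now use the notation of the Appendix in $\Pi\cong\R^n$. We take $x_0=x^t(z)$.
For $\phi=|y|^\theta$ we have
\[
\frac1t\int_{l\cap B}\phi\le C\Lambda(z)^{k\theta}
+\frac1t\var(\phi-\phi^t(z);l\cap B).
\]
Combining \eqref{holder}, the three steps and the Cauchy--Schwarz inequality, we
obtain
\begin{equation}\label{theta}
\Theta\le C\Lambda^{8+2k}\osc_\fa(x)^{r-4}
+C\Lambda^{8+k}\osc_2(\phi)^{1/\theta}\osc_{2\fa}(x)^{r-4}.
\end{equation}

\noindent
\emph{Step 4: summing over the scales.} Set $\fb=\beta(r-4)$, and define $\fb'$
by $\frac\beta{2\theta}+\frac\fb{\fb'}=1$. Raise \eqref{theta} to the power
$\beta$ and apply H\"older's inequality in $t$:
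\begin{equation}\label{summed}
\int_0^\infty\Theta^\beta\,\frac{dt}t\le
C\Big(\Lambda^{8+2k}(S_{\fa,\fb}\,x)^{r-4}\Big)^\beta
+C\Big(\Lambda^{8+k}(S_{2,2}\,\phi)^{1/\theta}(S_{2\fa,\fb'}\,x)^{r-4}\Big)^\beta .
\end{equation}

As $p\to\infty$, we have $\beta\to5/6$ and
\[
\frac np\to\frac35,\quad\frac\fa p\to\frac29,\quad\frac\fb p\to\frac16,\quad
\frac{\fb'}p\to\frac4{15},\quad\frac p{k\theta}\to\frac94 .
\]
For large $p$ it follows that $2\le\fa$, $2\fa<n+1$, $2\le\fb\le\fb'<p/2$ and
$p/(k\theta)>2$. Moreover
\[
1+\frac{n-1}\fa-\frac n\fb\to\frac1{10},\qquad
1+\frac{n-1}{2\fa}-\frac n{\fb'}\to\frac1{10}.
\]
So, by Lemma \ref{square}, the operators $S_{\fa,\fb}$ and $S_{2\fa,\fb'}$ are
bounded on $L^{p/2}(\Pi)$, and $S_{2,2}$ is bounded on $L^{p/(k\theta)}(\Pi)$.
Since $|x|\le CG^2$ and $\phi\le CG^{k\theta}$, the function
\[
\Psi=\Lambda+(S_{\fa,\fb}\,x)^{1/2}+(S_{2\fa,\fb'}\,x)^{1/2}
+(S_{2,2}\,\phi)^{1/(k\theta)}
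\]
satisfies $\int_\Pi\Psi^p\le C\int_\Pi G^p$. The right-hand side of
\eqref{summed} is at most $C\Psi^{w\beta}=C\Psi^p$. This proves Lemma
\ref{plane}, and with it Proposition \ref{cocycle}. \qed

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{general}}

We glue rescaled copies of the maps $u_K$, as in \cite{Be2} and in the uniform
boundedness principles of \cite{HaL,MV}.

Let $m=\dim\mM$. Rescale $u_K$ to period $1$, and regard it as a map $U_K$ on
$\R^m$ which does not depend on the last $m-p-1$ variables. By the theorems of
Fubini and Fatou,
\[
\rE(U_K,(0,1)^m)\le CL^p,\qquad
L^{-p}\,\Erel(U_K,(0,1)^m)\to\infty\quad\text{as }K\to\infty .
\]
Fix $\chi\in C_c^\infty(\R^m)$ equal to $1$ on $[-1,1]^m$. By Fubini's theorem,
there is $a\in[0,1]^m$ such that $X\mapsto U_K(a+\chi(X)X)$ is a Sobolev map with
energy at most $CL^p$. This map is constant outside a fixed ball, and it contains
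a translate of $U_K|_{(0,1)^m}$. At a bounded cost, we join its constant value to
the base point in an annulus.

Choose $K_i$ such that $L_i^{-p}\,\Erel(U_{K_i},(0,1)^m)\ge4^i$. Rescale the
corresponding map by the factor $r_i$ defined by $r_i^{m-p}L_i^p=2^{-i}$. Its
energy becomes at most $C2^{-i}$, and its relaxed energy at least $2^i$. Since
$\sum r_i<\infty$, all but finitely many of these maps fit into disjoint balls of
one coordinate chart of $\mM$. Extending by the base point, we obtain a map in
$W^{1,p}(\mM,\mN)$ with infinite relaxed energy. Weakly convergent sequences are
bounded, so this map is not a weak limit of smooth maps. \qed

\subsection{Proofs of Theorems \ref{lowest} and \ref{all}}

By the Jacobi identity, we may assume that the product in Theorem \ref{lowest}
has the form $g=[\gamma,g']$ with $\gamma\in\pi_k(\mN)$. If it has $\ell$ factors,
then $w=k\ell$ and $\beta=1-\frac1k+\frac1{k\ell}$. As $g$ has infinite order,
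$H(g)\ne0$ for some real-valued homomorphism $H$. Lemma \ref{automatic} gives
\eqref{sharp}, and Theorem \ref{general} applies.

In Theorem \ref{all}, the failure for integers $p\ge3$ follows from Lemma
\ref{golod} and Theorem \ref{lowest}. The same lemma gives $\pi_i(\mN)\ne0$ for
all $i\ge2$, so the failure for the other $p>2$ follows from
\cite[Theorem 3]{Be1}. Since $\mN$ is simply connected, smooth maps are strongly
dense for $p<2$ and sequentially weakly dense for $p=2$, by \cite{Ha}. \qed

\subsection{Proof of Theorem \ref{twins}}

Assertion (i) was proved in Section 4.1. Assertion (iii) follows from
\eqref{growth} and Theorem \ref{general}, since the outer factor of $g^-$ has
degree $2$ and $\beta>1/2$.

We turn to (ii). We may assume $m>p$. We extend the given map by inversion in
$\partial\B^m$ and rescale, so that it is defined on $(0,1)^m$ and the original
ball is compactly contained in this cube. By the density of $\mathcal R$, a
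diagonal argument and mollification, it suffices to prove the following.
\emph{Every $u\in\mathcal R$ is, on compact subsets of $(0,1)^m$, a limit in
measure of Lipschitz maps into $\mN^+$ with energy at most $C(\rE(u)+1)$.}

Let $\Sigma,\hat h,\hat\kappa$ be given by Proposition \ref{cocycle}. For small
$\varepsilon>0$, let $\mathcal K$ be the complex formed by the cubes of a
uniformly random translate of $\varepsilon\Z^m$ which lie in $(0,1)^m$. Almost
surely its $p$-skeleton $\mathcal K^p$ avoids $\Sigma$.

\medskip\noindent
\emph{Step 1: chains at dyadic scales.} In each dyadic subcube of $[0,1]^m$,
choose a point uniformly at random, independently of the other points and of
$\mathcal K$. Almost surely, all $p$-simplices spanned by these points avoid
$\Sigma$. We label the dyadic cubes of side $2^{-j}$ by $\{0,\dots,2^j-1\}^m$.

Let $f$ be a unit face of this lattice. Triangulate it in the standard way, by
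monotone edge paths, and replace each vertex by the corresponding random point.
This defines a chain map $\Phi_j$ from cubical chains to oriented affine chains.

For a face $F$ of $\mathcal K$, let $F_j$ be the box obtained by applying
$\lfloor2^j\,\cdot\,\rfloor$ to the endpoints of its factors. We regard $F_j$ as
a cubical chain of dimension $\dim F$, equal to zero if the box degenerates. The
map $F\mapsto F_j$ is a chain map, and $F_0=0$ if $\dim F>0$. Also
$F_j=\pi F_{j+1}$, where $\pi$ is the chain map defined in the same way by
$\lfloor\cdot/2\rfloor$.

Both $\Phi_{j+1}f$ and $\Phi_j\pi f$ are carried by the abstract simplex spanned
by the vertices of $f$ and their dyadic parents. The acyclic carrier lemma gives
operators $D_j$ such that
\[
\Phi_{j+1}-\Phi_j\pi=\partial D_j+D_j\partial,
\]
where $D_jf$ is a sum of at most $C$ oriented faces of that simplex. For each
$p$-face $F$ of $\mathcal K$, we set
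\[
d(F)=\sum_{j\ge0}\hat\kappa(D_jF_{j+1})\in\Z .
\]
The sum is finite: for large $j$ its simplices are small and close to $F$, so
that $\hat h$ and ${\rm ch}$ vanish on them.

Let $Q$ be a $(p+1)$-face of $\mathcal K$. Since $\hat\kappa$ is a cocycle, the
sum defining $d(\partial Q)$ telescopes. For large $j$ we get
\begin{equation}\label{cobound}
d(\partial Q)=\hat\kappa(\Phi_jQ_j)
=\hat h(\Phi_j\partial Q_j)-{\rm ch}(\Phi_jQ_j)=-H\big([u|_{\partial Q}]\big).
\end{equation}
Indeed, the term with $\hat h$ vanishes. Moreover ${\rm ch}(\Phi_jQ_j)$ is the
class of $u$ on the polyhedral sphere $\Phi_j\partial Q_j$, which is homotopic to
$\partial Q$ in the complement of $\Sigma$.

\medskip\noindent
\emph{Step 2: the cost of $d$.} Fix a unit $p$-face $f$ of the lattice of level
$j+1$. The expected number of faces $F$ such that $f$ occurs in $F_{j+1}$ is at
most $(2^{-j}/\varepsilon)^{m-p}$. Indeed, $F$ is determined in the $p$ tangent
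directions, and each of its other coordinates must lie in a given interval of
length $2^{-j-1}$.

The vertices of a simplex of $D_jf$ have joint density at most $C2^{jm(p+2)}$.
As $f$ varies, these densities are supported in subsets of
$\mathcal S_{C2^{-j}}$ with bounded overlap. By \eqref{growth}, the
subadditivity of $|\cdot|^\beta$ and \eqref{mainest},
\[
\Ex\Big[\varepsilon^{m-p}\sum_F\nu\big(d(F)g^+\big)\Big]
\le C\sum_j2^{j(p+m(p+1))}\int_{\mathcal S_{C2^{-j}}}|\hat\kappa|^\beta
\le C\,\rE(u).
\]
By Fubini's theorem, $\varepsilon^{m-p}\rE(u,\mathcal K^p)$ also has expectation
at most $C\,\rE(u)$. We fix a realization for which both quantities are at most
$C\,\rE(u)$.

\medskip\noindent
\emph{Step 3: removing the singularities.} On each $p$-face $F$, modify $u$ in a
very small ball by inserting an almost minimizing bubble of class $d(F)g^+$. We
obtain a Lipschitz map $U:\mathcal K^p\to\mN^+$ such that
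\[
\varepsilon^{m-p}\rE(U,\mathcal K^p)\le C(\rE(u)+1).
\]
By \eqref{cobound}, $U$ extends continuously to $\mathcal K^{p+1}$. Since
$\mathcal K$ is contractible, $\mathcal K^p$ is contractible inside
$\mathcal K^{p+1}$. Hence $U$ is null-homotopic.

We now extend $U$ one skeleton at a time, following \cite{W}. Suppose that $U$
is Lipschitz and null-homotopic on $\mathcal K^i$, where $i\ge p$. Then it has a
Lipschitz extension $\tilde U$ to $\mathcal K$. On each $(i+1)$-face, in
coordinates centered on that face, we set
\[
U(X)=\tilde U\big(X/\max(\varrho,\,2|X|_\infty/\varepsilon)\big).
\]
This map is homotopic to $\tilde U|_{\mathcal K^{i+1}}$, so it is again
null-homotopic. As $i+1>p$, we have
$\rE(U,\mathcal K^{i+1})\le C\varepsilon\,\rE(U,\mathcal K^i)+o(1)$ when
$\varrho\to0$.

We end with a Lipschitz map $U_\varepsilon$ on $\mathcal K$, with energy at most
$C(\rE(u)+1)$. If the bubbles and the parameters $\varrho$ are small enough, then
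outside a set of measure at most $\varepsilon$, the point $U_\varepsilon(X)$ is a
value taken by $u$ in the cube containing $X$. Since $u$ is continuous almost
everywhere, $U_\varepsilon\to u$ in measure. \qed

\appendix
\section{Appendix: oscillations along lines}

Fix a real radial function $\psi\in C_c^\infty(B(0,1))$ on $\R^n$, with mean
zero, such that $\int_0^\infty\psi_s*\psi_s\,\frac{ds}s=\delta_0$, where
$\psi_s=s^{-n}\psi(\cdot/s)$. For a vector-valued function $\phi$, we set
$\phi^t=\int_t^\infty\psi_s*\psi_s*\phi\,\frac{ds}s$. The kernel of this operator
is bounded by $Ct^{-n}$ and supported in $B(0,2t)$, so that
$|\phi^t(z)|\le C\fint_{B(z,2t)}|\phi|$. With $\var$ as in \eqref{defvar}, we
define
\begin{gather*}
\osc_\fa(\phi)(z,t)=\Big(t^{1-n}\int\Big[\frac1t
\var\big(\phi-\phi^t(z);\,l\cap B(z,2t)\big)\Big]^\fa dl\Big)^{1/\fa},\\
S_{\fa,\fb}\,\phi(z)=\Big(\int_0^\infty\osc_\fa(\phi)(z,t)^\fb\,
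\frac{dt}t\Big)^{1/\fb}.
\end{gather*}

\begin{lemma}\label{square}
Assume that $2\le\fa<n+1$, $2\le\fb<\fc<\infty$ and
$\frac n\fb<1+\frac{n-1}\fa$. Then
$\|S_{\fa,\fb}\,\phi\|_{L^\fc}\le C\|\phi\|_{L^\fc}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a gain at high frequencies.} We claim that there is
$\epsilon\in(0,1)$ such that, for $0<s\le1$,
\begin{equation}\label{gain}
\big\|\var(\psi_s*f;\,l\cap B(0,2))\big\|_{L^\fa(dl)}
\le Cs^\epsilon\|f\|_{L^\fb(B(0,3))}.
\end{equation}
We may assume that $f$ is supported in $B(0,3)$. Set $F=\psi_s*f$. Since
$\var\le{\rm X}|F|$, Drury's estimate \eqref{drury} and H\"older's inequality
give \eqref{gain} with $\epsilon=0$, for all admissible $(\fa,\fb)$.

Now let $\fa=\fb=2$. Let $N(l)$ be the supremum of $|\int_IF|$ over the segments
$I\subset l\cap B(0,2)$. Then $\var\le N^{1/3}({\rm X}|F|)^{2/3}$. The indicator
functions of these segments are bounded in $H^{1/4}(\R)$, so that
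$N(l)\le C\|F|_l\|_{H^{-1/4}}$. By Plancherel's theorem,
\[
\int N^2\,dl\le C\int|\hat F(\zeta)|^2\fint_{\Sp^{n-1}}
\frac{de}{|\zeta\cdot e|^{1/2}}\,d\zeta
\le C\int\frac{|\hat\psi(s\zeta)|^2}{|\zeta|^{1/2}}\,|\hat f(\zeta)|^2\,d\zeta
\le Cs^{1/2}\|f\|_{L^2}^2 .
\]
This gives \eqref{gain} with $\epsilon=1/12$.

For any other admissible pair, the segment from $(1/2,1/2)$ to $(1/\fa,1/\fb)$
can be prolonged slightly within the admissible range. Since $\var$ is a norm,
the Riesz--Thorin theorem for Banach-valued operators proves the claim.

\medskip\noindent
\emph{Step 2: summation.} For $s\ge1$, the gradient of $\psi_s*f$ on $B(0,2)$ is
at most $Cs^{-1}\fint_{B(0,3s)}|f|$. We write
\[
\phi-\phi^1(0)=\int_0^1\psi_s*\psi_s*\phi\,\frac{ds}s+\big(\phi^1-\phi^1(0)\big).
\]
We apply \eqref{gain} to the first term and the gradient bound to the second,
with $f=\psi_s*\phi$. After translation and scaling, we obtain
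\[
\osc_\fa(\phi)(z,t)\le C\int_0^\infty\min\Big(\frac st,\frac ts\Big)^\epsilon
\Big(\fint_{B(z,3\max(s,t))}|\psi_s*\phi|^\fb\Big)^{1/\fb}\frac{ds}s .
\]
Hence, for every weight $\omega\ge0$, Jensen's inequality and Fubini's theorem
give
\[
\int(S_{\fa,\fb}\,\phi)^\fb\,\omega
\le C\int\Big(\int_0^\infty|\psi_s*\phi|^\fb\,\frac{ds}s\Big)M\omega .
\]
The inner integral is at most
$C(M\phi)^{\fb-2}\int_0^\infty|\psi_s*\phi|^2\frac{ds}s$. By the
Littlewood--Paley inequality and the maximal theorem, the right-hand side is
therefore at most $C\|\phi\|_{L^\fc}^\fb\|\omega\|_{L^{(\fc/\fb)'}}$. The lemma
follows by duality.
\end{proof}

\end{document}
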